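\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\cf}{cf}
\newcommand{\op}{\mathrm{op}}
\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\newtheorem{prop}[twr]{Proposition}
\newtheorem{cor}[twr]{Corollary}
\newtheorem{problem}[twr]{Problem}

\begin{document}
\pagestyle{plain}
\title{An injective Banach space which is not isomorphic to a Banach lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the theorem of Nachbin, Goodner and Kelley on spaces with projection constant $1$ has no isomorphic counterpart. We construct, in ZFC, a Banach space which is complemented in every superspace but is not isomorphic to any Banach lattice. As a consequence, over both the real and the complex field there is an injective Banach space which is not isomorphic to a space of continuous functions on a compact set. This solves in the negative the classical problem of whether every injective Banach space is isomorphic to a $1$-injective one.
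\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a Banach space, real unless stated otherwise, and let $\lambda \geq 1$. The space $Y$ is called \emph{$\lambda$-injective}, or a \emph{$P_\lambda$-space}, if every Banach space containing $Y$ isometrically admits a projection onto $Y$ of norm at most $\lambda$. It is called \emph{injective} if it is $\lambda$-injective for some $\lambda$. The infimum of such numbers $\lambda$ is the \emph{absolute projection constant} of $Y$.

The case $\lambda=1$ has been understood since the 1950s. By the theorem of Nachbin \cite{nachbin}, Goodner \cite{goodner} and Kelley \cite{kelley}, a space is $1$-injective if and only if it is isometric to $C(K)$ for an extremally disconnected compact Hausdorff space $K$. Operators into such a space extend to every superspace without increase of the norm. Hasumi \cite{hasumi} proved the same for complex scalars. Every isomorphic copy of such a space is injective, and this leads to one of the oldest questions about projections: \emph{is every injective Banach space isomorphic to a $1$-injective space, or at least to some space $C(K)$?} We refer to \cite[Section 2.f]{lt1}, \cite{zippinsurvey} and \cite{aviles} for its history.

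The known partial results pointed to a positive answer. An infinite-dimensional injective subspace of $\ell_\infty$ is isomorphic to $\ell_\infty$ (Lindenstrauss \cite{lindenstrauss}). Every infinite-dimensional injective space contains $\ell_\infty$ (Rosenthal \cite{rosenthal}). An injective bidual space is isomorphic to some $\ell_\infty(\Gamma)$ (Haydon \cite{haydon}). A space $C(K)$ which is $\lambda$-injective for some $\lambda<2$ is $1$-injective (see Isbell and Semadeni \cite{isbell}). In the opposite direction, Plebanek and Salguero-Alarc\'on \cite{plebanek} found a complemented subspace of a space $C(K)$ which is not isomorphic to a space of this form, and it was shown in \cite{hevia} that it is not isomorphic to a Banach lattice. Their compact space is scattered, so their example does not contain $\ell_\infty$ and is not injective.

The question belongs to a wider programme of finding out what remains of the isometric theory of projections when the norm $1$ is replaced by a larger number. For relative projection constants this programme is pursued by Kobos in \cite{kobos2015} and \cite{koboshyper}. For absolute projection constants, Zippin \cite{zippin} proved that a finite-dimensional $(1+\varepsilon)$-injective space is close to $\ell_\infty^n$ when $\varepsilon$ is small. His estimate was recently improved in fixed dimension by Kobos \cite{kobosstab}, and uniformly in the dimension by Der\k{e}gowska and Lewandowska \cite{deregowska}.

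Our purpose is to answer the question above in the negative. The main result is the following.

\begin{twr}
\label{main}
There exists a $2^{88}$-injective Banach space $Y$ such that none of the spaces $Y, Y^2, Y^3, \ldots$ is isomorphic to a Banach lattice.
\end{twr}

\begin{cor}
\label{corollary}
Over the real field, and also over the complex field, there exists an injective Banach space which is not isomorphic to $C(L)$ for any compact Hausdorff space $L$. In particular, it is not isomorphic to any $1$-injective space.
\end{cor}

No axioms beyond ZFC are used, and we have not tried to make the constant small. The heart of the proof is a $1$-injective space so rigid that it remembers the geometry of the finite-dimensional spaces placed over it. We say that two spaces are \emph{$C$-isomorphic} if there is an isomorphism $T$ between them with $\|T\|\|T^{-1}\| \leq C$. A basis is \emph{$C$-unconditional} if all changes of signs of the coefficients are operators of norm at most $C$.

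\begin{twr}
\label{transfer}
There exist an extremally disconnected compact Hausdorff space $K$ and pairwise disjoint nonempty clopen sets $K_1, K_2, \ldots \subset K$ with the following property. If $E_1, E_2, \ldots$ are nonzero finite-dimensional normed spaces and the space
\begin{equation}
\label{sum}
Y = \Big( \bigoplus_{j=1}^{\infty} C(K_j, E_j) \Big)_{\ell_\infty}
\end{equation}
is $C$-isomorphic to a Banach lattice, then every $E_j$ has a $C$-unconditional basis.
\end{twr}

To apply it we need finite-dimensional spaces with bounded projection constants and without good unconditional bases. They are the duals of the spaces in the next statement.

\begin{prop}
\label{finite}
For every integer $h \geq 1$ there exist integers $N \geq n \geq 1$ and an $n$-dimensional subspace $X \subset \ell_1^N$, complemented by a projection of norm at most $2^{88}$, with the following property. Whenever $V: X \to \ell_1^r$ and $U: \ell_1^r \to X$ satisfy $UV = \id_X$, we have
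$$ r \, \|U\| \, \|V\| \geq 2^{h-5} n. $$
\end{prop}

The case $r=n$ shows that the Banach--Mazur distance to $\ell_\infty^n$ is not bounded by a function of the projection constant (compare \cite[Problem 23]{lassak}). This alone does not settle the problem of injective spaces. Indeed, the $\ell_\infty$-sum of the duals of these spaces is isomorphic to $\ell_\infty$ by \cite{lindenstrauss}. The role of Theorem \ref{transfer} is to prevent this collapse.

Several earlier ideas enter the argument. The space $K$ is built from an entangled set of reals, whose existence is due to Bonnet and Shelah \cite{bonnet} and to Todor\v{c}evi\'c \cite{todorcevic}. The use of uncountable colourings to rule out operators goes back to Shelah and Stepr\=ans \cite{shelah}. Spaces $C(K)$ with few operators, necessarily not injective, were constructed by Koszmider \cite{koszmider}. Lemma \ref{inside} is a disjointification argument in the spirit of \cite{rosenthal}, and Lemma \ref{haagerup} is a version of Haagerup's inequality \cite{haagerup}.

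In Section \ref{secrigid} we construct the space $K$, and in Section \ref{sectransfer} we prove Theorem \ref{transfer}. Sections \ref{secconv} and \ref{secfinite}, which are independent of the preceding two, contain the proof of Proposition \ref{finite}. Theorem \ref{main} and Corollary \ref{corollary} are deduced in Section \ref{secmain}. The last section lists some questions that remain open.

\section{Lemma about a rigid compact space}
\label{secrigid}

Let $\mathfrak{c}$ be the cardinality of the continuum and let $\kappa = \cf(\mathfrak{c})$. This is a regular uncountable cardinal. By \emph{thinning} a family of size $\kappa$ we mean passing to a subfamily of size $\kappa$. Every function with countably many values becomes constant after thinning. All tuples in this section have pairwise distinct entries, and two tuples are \emph{disjoint} if they have no entry in common.

The first lemma is the theorem on entangled sets from \cite{bonnet} and \cite{todorcevic}. We include its short proof.

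\begin{lem}
\label{entangled}
There exists a set $\mathcal{E} \subset \mathbb{R}$ of size $\kappa$ with the following property. For every $n \geq 1$, every family $\mathcal{F}$ of $\kappa$ pairwise disjoint $n$-tuples from $\mathcal{E}$ and all signs $\epsilon_1, \ldots, \epsilon_n$, there are $a, b \in \mathcal{F}$ such that $\epsilon_i(b_i - a_i) > 0$ for $1 \leq i \leq n$.
\end{lem}

\begin{proof}
Let $(F_\beta)_{\beta < \mathfrak{c}}$ list all closed subsets of all the spaces $\mathbb{R}^n$, $n \geq 2$. We choose distinct reals $(y_\alpha)_{\alpha < \mathfrak{c}}$ recursively, subject to the following rule. If $\beta, \alpha_1, \ldots, \alpha_{n-1} < \alpha$ and there is exactly one $y$ with $(y_{\alpha_1}, \ldots, y_{\alpha_{n-1}}, y) \in F_\beta$, then $y_\alpha \neq y$. Fewer than $\mathfrak{c}$ values are excluded at each step. Let $\Lambda$ be a cofinal subset of $\mathfrak{c}$ of order type $\kappa$ and put $\mathcal{E} = \{y_\alpha : \alpha \in \Lambda\}$.

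We use induction on $n$, the case $n=1$ being obvious. Let $n \geq 2$. After thinning $\mathcal{F}$ and permuting the coordinates, we can assume that in each tuple the last entry has the largest index. Let $F_\beta$ be the closure of $\mathcal{F}$. For all but fewer than $\kappa$ tuples $a \in \mathcal{F}$ the index of $a_n$ exceeds $\beta$. For such $a$ the set $\{y : (a_1, \ldots, a_{n-1}, y) \in F_\beta\}$ contains $a_n$, so by our rule it has at least two points. Hence there are two disjoint open intervals with rational endpoints which both meet this set for $\kappa$ many $a \in \mathcal{F}$.

By the inductive hypothesis, two of these tuples $a, b$ satisfy the required inequalities for $i<n$. Using the two intervals in the appropriate order, we can change their last entries so as to obtain two points of $F_\beta$ which satisfy all $n$ inequalities. These inequalities are strict, so they also hold for two nearby points of $\mathcal{F}$.
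\end{proof}

\begin{lem}
\label{graph}
There exists a graph on the vertex set $\kappa$, with adjacency denoted by $\sim$, which has the following property. For every family $(v^1_\xi, \ldots, v^n_\xi)_{\xi < \kappa}$ of pairwise disjoint $n$-tuples of vertices and every $I \subset \{1, \ldots, n\}$ there are $\xi \neq \eta$ such that
\begin{itemize}
\item for $i \neq j$ we have $v^i_\xi \sim v^j_\eta$ if and only if $v^i_\xi \sim v^j_\xi$;
\item $v^i_\xi \sim v^i_\eta$ if and only if $i \in I$.
\end{itemize}
\end{lem}

\begin{proof}
Split $\mathcal{E}$ into disjoint pairs $(a_v, b_v)$, $v < \kappa$, and let $v \sim w$ mean that $(a_v - a_w)(b_v - b_w) > 0$. An $n$-tuple of vertices gives a $2n$-tuple of reals. After thinning, the entries of these $2n$-tuples lie in $2n$ fixed disjoint rational intervals, one for each position. The first condition then holds for all $\xi \neq \eta$. The second one is obtained from Lemma \ref{entangled}, with equal signs at the two positions corresponding to $i \in I$ and opposite signs for $i \notin I$.
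\end{proof}

The main result of this section says, informally, that no part of $K$ can be copied to a place disjoint from it.

\begin{lem}
\label{rigid}
There exists an infinite extremally disconnected compact Hausdorff space $K$ in which every nonempty clopen set $W$ contains nonempty clopen sets $(U_v)_{v \in \mathcal{V}}$, $|\mathcal{V}| = \kappa$, with the following property. Suppose that $\mathcal{V}' \subset \mathcal{V}$ has size $\kappa$ and that $(O_v)_{v \in \mathcal{V}'}$ are nonempty open subsets of $K \setminus W$. Then for every $n$ there are $v_1, \ldots, v_n \in \mathcal{V}'$ such that
$$ U_{v_1}, \ldots, U_{v_n} \text{ are pairwise disjoint} \quad \text{and} \quad O_{v_1} \cap \ldots \cap O_{v_n} \neq \emptyset. $$
\end{lem}

\begin{proof}
Assign to each vertex $v < \kappa$ a \emph{label} $(A_v, B_v)$, consisting of two finite sets of ordinals smaller than $v$. Do this so that every pair of finite subsets of $\kappa$ is the label of $\kappa$ many vertices. Let $S$ be the family of all sets $s \subset \kappa$ such that
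\begin{enumerate}
\item[(a)] if $v \in s$, then $A_v \subset s$ and $B_v \cap s = \emptyset$;
\item[(b)] $s$ does not contain two adjacent vertices with the same label.
\end{enumerate}
Then $S$ is a closed subset of $\{0,1\}^\kappa$. It is infinite, since it contains $\{v\}$ whenever $v$ has the label $(\emptyset, \emptyset)$. A base of its topology is given by the clopen sets
$$ [A,B] = \{ s \in S : A \subset s, \ B \cap s = \emptyset \}, \qquad A, B \text{ finite}. $$
For a finite set $A$, let $\bar{A}$ be the smallest superset of $A$ which contains $A_v$ together with each of its elements $v$. It is finite by K\"onig's lemma, and no element of $\bar{A}$ exceeds $\max A$. If $s \in [A,B]$, then $\bar{A} \subset s$ and so $\bar{A} \in [A,B]$. In particular, the finite sets are dense in $S$.

Let $K$ be the Stone space of the complete Boolean algebra of regular open subsets of $S$. It is infinite and extremally disconnected. The algebra of clopen subsets of $S$ embeds into the algebra of clopen subsets of $K$, and every nonempty open subset of $K$ contains the image of a nonempty set $[A,B]$. By shrinking $W$, and afterwards the sets $O_v$, we see that it is enough to prove the assertion in the space $S$ for a nonempty set $W = [A,B]$.

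Let $\mathcal{V}$ be the set of vertices with the label $(A,B)$ and let $U_v = \{ s \in S : v \in s\}$ for $v \in \mathcal{V}$. By (a) we have $U_v \subset W$. Every element of $\mathcal{V}$ is larger than all elements of $\bar{A} \cup B$. It follows that $\bar{A} \cup \{v\}$ satisfies (a) and (b), so $U_v \neq \emptyset$. By (b), adjacent vertices of $\mathcal{V}$ give disjoint sets $U_v$.

Call a finite nonempty set $Q \subset \mathcal{V}'$ \emph{good} if its elements are pairwise adjacent and the set $O_Q = \bigcap_{v \in Q} O_v$ is nonempty. We need arbitrarily large good sets. Singletons are good, and we claim that
\begin{quote}
among any $\kappa$ pairwise disjoint good sets of the same size $l$ there are two whose union is good.
\end{quote}
Applying the claim $\kappa$ times, each time after removing the sets already used, we get $\kappa$ pairwise disjoint good sets of size $2l$. So the claim implies the lemma.

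Let $(Q_\xi)_{\xi < \kappa}$ be as in the claim. Choose a finite set $s_\xi \in O_{Q_\xi}$. Since $s_\xi \notin W$, we have $s_\xi \cap \mathcal{V} = \emptyset$. Choose also a finite set $D_\xi \supset s_\xi$ which contains $A_u \cup B_u$ for all $u \in s_\xi$, and which is so large that every $s \in S$ with $s \cap D_\xi = s_\xi$ belongs to $O_{Q_\xi}$. By the $\Delta$-system lemma and further thinning we can assume that
\begin{itemize}
\item there is a set $R$ with $D_\xi \cap D_\eta = R$ for $\xi \neq \eta$, and $s_\xi \cap R$ does not depend on $\xi$;
\item $s_\xi \setminus R = \{u^1_\xi, \ldots, u^p_\xi\}$ with $p \geq 0$ independent of $\xi$;
\item if for some $i$ and $\xi$ both sets in the label of $u^i_\xi$ are contained in $R$, then the label of $u^i_\eta$ is the same for all $\eta$.
\end{itemize}
The tuples obtained by listing first $Q_\xi$ and then $u^1_\xi, \ldots, u^p_\xi$ are pairwise disjoint. Apply Lemma \ref{graph} to them with $I = \{1, \ldots, l\}$. We get $\xi \neq \eta$ such that the elements of $Q_\xi \cup Q_\eta$ are pairwise adjacent, and such that $u^i_\xi \sim u^j_\eta$ can hold only if $i \neq j$ and $u^i_\xi \sim u^j_\xi$.

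Put $s = s_\xi \cup s_\eta$. Then $s \cap D_\xi = s_\xi$ and $s \cap D_\eta = s_\eta$, so $s$ satisfies (a). If it violated (b), there would be adjacent vertices $u^i_\xi$ and $u^j_\eta$ with the same label. Both sets in this label would be contained in $D_\xi \cap D_\eta = R$, so it would also be the label of $u^j_\xi$. As $u^i_\xi \sim u^j_\xi$, this contradicts (b) for $s_\xi$. Hence $s \in S$, and therefore $s \in O_{Q_\xi} \cap O_{Q_\eta}$. The claim is proved.
\end{proof}

\section{Proof of Theorem \ref{transfer}}
\label{sectransfer}

Let $K$ be the space from Lemma \ref{rigid} and let $K_1, K_2, \ldots$ be any pairwise disjoint nonempty clopen subsets of $K$. We regard the elements of the space \eqref{sum} as bounded functions on $\Omega = \bigcup_j K_j$ which are continuous and $E_j$-valued on each $K_j$. A function is \emph{supported in} a set if it vanishes outside that set.

Suppose that $Y$ is $C$-isomorphic to a Banach lattice. Transporting the structure, we obtain a lattice order on $Y$ and a lattice norm $\|\cdot\|_0$ with
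$$ \|y\| \leq \|y\|_0 \leq C \|y\|, \qquad y \in Y. $$
Throughout this section $|y|$ and $\leq$ refer to this order, which a priori has nothing to do with the values of functions. We shall use the Riesz decomposition property: if $|z| \leq |y_1| + |y_2|$, then $z = z_1 + z_2$ with $|z_1| \leq |y_1|$ and $|z_2| \leq |y_2|$. For $t \in \Omega$ put
$$ \nu_t(y) = \sup \{ \|z(t)\| : z \in Y, \ |z| \leq |y| \}. $$
By the decomposition property $\nu_t$ is a seminorm. It is a lattice seminorm, that is, $|y| \leq |y'|$ implies $\nu_t(y) \leq \nu_t(y')$. Moreover,
\begin{equation}
\label{nu}
\|y(t)\| \leq \nu_t(y) \leq C \|y\|.
\end{equation}
We shall find points $t$ at which $\nu_t(y)$ is almost controlled by $y(t)$ for all $y$ in a suitable order ideal.

\begin{lem}
\label{few}
Let $y_1, \ldots, y_n \in Y$ have norms at most $1$ and be supported in pairwise disjoint sets, and let $|z_i| \leq |y_i|$. If $t \in K_j$ and $\|z_i(t)\| \geq \varepsilon > 0$ for all $i$, then $n \leq 3 (C \dim E_j / \varepsilon)^2$.
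\end{lem}

\begin{proof}
By the Cauchy--Schwarz and Khintchine inequalities, the inequality
$$ \sum_{i=1}^n |y_i| \leq \sqrt{3n} \cdot 2^{-n} \sum_{\epsilon \in \{-1,1\}^n} \Big| \sum_{i=1}^n \epsilon_i y_i \Big| $$
holds for real numbers. It involves only linear and lattice operations, so it holds in every Banach lattice \cite[Theorem 1.d.1]{lt2}. Since $\|\sum \epsilon_i y_i\| \leq 1$, we get $\| \sum \pm z_i \| \leq \| \sum |y_i| \|_0 \leq C \sqrt{3n}$ for all choices of signs. On the other hand, expanding in an Auerbach basis of $E_j$ gives
$$ n \varepsilon \leq \sum_{i=1}^n \|z_i(t)\| \leq \dim E_j \cdot \max_{\pm} \Big\| \sum_{i=1}^n \pm z_i(t) \Big\|. $$
The two estimates yield the assertion.
\end{proof}

\begin{lem}
\label{inside}
For every $j$ and $\varepsilon > 0$ there is a nonempty clopen set $W \subset K_j$ such that $\nu_t(y) \leq \varepsilon \|y\|$ whenever $t \in W$, the function $y$ is supported in $W$, and $y(t) = 0$.
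\end{lem}

\begin{proof}
Suppose that there is no such set. Put $W_1 = K_j$ and assume that a nonempty clopen set $W_i \subset K_j$ has been defined. There are $t \in W_i$ and $y_i$ supported in $W_i$ with $y_i(t) = 0$ and $\nu_t(y_i) > \varepsilon \|y_i\|$. By \eqref{nu} this strict inequality survives if we replace $y_i$ by zero on a sufficiently small clopen neighbourhood of $t$. So we can assume that $y_i$ vanishes near $t$ and that $\|y_i\| = 1$. Choose $z_i$ with $|z_i| \leq |y_i|$ and $\|z_i(t)\| > \varepsilon$. Let $W_{i+1} \subset W_i$ be a clopen neighbourhood of $t$ on which $y_i$ vanishes and the values of $z_i$ have norm greater than $\varepsilon$.

The functions $y_i$ are supported in the disjoint sets $W_i \setminus W_{i+1}$. For large $n$, any point of $W_{n+1}$ contradicts Lemma \ref{few}.
\end{proof}

The next lemma is the only place where the special structure of $K$ is needed.

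\begin{lem}
\label{outside}
Every nonempty clopen set $W \subset K_j$ contains a nonempty clopen set $U$ such that, whenever $y$ is supported in $U$ and $|z| \leq |y|$, the function $z$ is supported in $W$.
\end{lem}

\begin{proof}
Let $(U_v)_{v \in \mathcal{V}}$ be the subsets of $W$ given by Lemma \ref{rigid}, and suppose that none of them has this property. Then for every $v$ there are $y_v$ of norm $1$ supported in $U_v$, and $z_v$ with $|z_v| \leq |y_v|$, such that $z_v$ is nonzero at some point of $\Omega \setminus W$. By continuity there are an index $j_v$, a rational number $\varepsilon_v > 0$ and a nonempty open set $O_v \subset K_{j_v} \setminus W$ on which the values of $z_v$ have norm at least $\varepsilon_v$.

The pair $(j_v, \varepsilon_v)$ is constant on a set $\mathcal{V}' \subset \mathcal{V}$ of size $\kappa$. For every $n$, Lemma \ref{rigid} gives $v_1, \ldots, v_n \in \mathcal{V}'$ such that the sets $U_{v_i}$ are pairwise disjoint and the sets $O_{v_i}$ have a common point. For large $n$ this contradicts Lemma \ref{few}.
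\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Fix $j$. For each integer $i \geq 1$ let $W_i \subset K_j$ be given by Lemma \ref{inside} with $\varepsilon = 1/i$, let $U_i \subset W_i$ be given by Lemma \ref{outside}, and pick $t_i \in U_i$. Let $\mathcal{I}_i$ be the order ideal generated by the functions supported in $U_i$. It consists of all $z$ such that $|z| \leq |y_1| + \ldots + |y_p|$ for some $y_1, \ldots, y_p$ supported in $U_i$. By the decomposition property and Lemma \ref{outside}, all elements of $\mathcal{I}_i$ are supported in $W_i$.

Let $y \in \mathcal{I}_i$ and write $y = y' + y''$, where $y'$ equals $y(t_i)$ on $U_i$ and zero elsewhere. Then $y''$ is supported in $W_i$, vanishes at $t_i$, and has norm at most $2\|y\|$. By \eqref{nu} and Lemma \ref{inside},
\begin{equation}
\label{almost}
\|y(t_i)\| \leq \nu_{t_i}(y) \leq C \|y(t_i)\| + \frac{2}{i} \|y\|, \qquad y \in \mathcal{I}_i.
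\end{equation}

Let $\mathcal{L}$ be the vector lattice of all bounded sequences $\mathbf{y} = (y_i)$ with $y_i \in \mathcal{I}_i$, ordered coordinatewise. Fix a free ultrafilter $\mathcal{U}$ on the positive integers and put
$$ \nu(\mathbf{y}) = \lim_{\mathcal{U}} \nu_{t_i}(y_i), \qquad \pi(\mathbf{y}) = \lim_{\mathcal{U}} y_i(t_i) \in E_j. $$
Then $\nu$ is a lattice seminorm on $\mathcal{L}$. The linear map $\pi : \mathcal{L} \to E_j$ is surjective, because $\mathcal{I}_i$ contains the functions which are constant on $U_i$ and zero elsewhere. By \eqref{almost},
$$ \|\pi(\mathbf{y})\| \leq \nu(\mathbf{y}) \leq C \|\pi(\mathbf{y})\|. $$
Thus $\ker \pi = \ker \nu$ is an order ideal, and $\mathcal{L} / \ker \nu$ is a normed lattice which is $C$-isomorphic to $E_j$. A finite-dimensional normed lattice has a basis consisting of disjoint elements, and such a basis is $1$-unconditional. Hence $E_j$ has a $C$-unconditional basis.
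\end{proof}

\section{Estimating the overlap of a convolution with rank-one kernels}
\label{secconv}

We turn to the finite-dimensional ingredient. In this section we construct a convolution operator on $\ell_1(G)$, for a finite group $G$, whose matrix has only a small overlap with any matrix of rank one. We fix the constants
$$ m = 2^{22}, \qquad k = 128 m^3 = 2^{73}, \qquad \theta = 2^9, $$
and the polynomial
$$ F(z) = \Big( \frac{1 + z + \ldots + z^{m-1}}{m} \Big)^4 = \sum_{l=0}^{4m-4} f_l z^l. $$
Its coefficients are positive and sum to $1$, and
\begin{equation}
\label{smooth}
F(z)(1-z)^4 = m^{-4} (1 - z^m)^4.
\end{equation}

The product of finitely supported functions on a group will mean their convolution, and a group element is identified with the indicator of the corresponding singleton. We write $\|\gamma\|_{\op}$ for the norm of left convolution by $\gamma$ on $\ell_2$ of the group. This norm does not change when the group is enlarged, and $\|\gamma\|_\infty \leq \|\gamma\|_2 \leq \|\gamma\|_{\op}$. The adjoint operator is the convolution by $\gamma^*(x) = \overline{\gamma(x^{-1})}$.

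Let $q$ be a prime, let $M$ be the additive group $\mathbb{F}_q^3$, and let $D = \{(a, b, ab) : a, b \in \mathbb{F}_q\} \subset M$.

\begin{lem}
\label{paraboloid}
We have $\|1_D - 1/q\|_{\op} \leq q$. Moreover, there is a real function $\mu$ on $M$ such that $|\mu| = q^{-2} 1_D$ and $\|\mu * \mu\|_1 \leq \sqrt{3/q}$.
\end{lem}

\begin{proof}
The function $1_D - 1/q$ has mean zero. Its Fourier coefficient at a nonzero $\xi \in M$ is $\sum_{a,b} e^{2\pi i (\xi_1 a + \xi_2 b + \xi_3 ab)/q}$. Summing first over $b$, we see that its modulus is $q$ if $\xi_3 \neq 0$ and zero otherwise. This proves the first assertion.

Choose the signs of $\mu$ independently and uniformly at random. A quadruple of points of $D$ contributes to $\mathbb{E}\|\mu * \mu\|_2^2$ only if it splits into two pairs of equal points. There are at most $3q^4$ such quadruples and each contributes at most $q^{-8}$. So for some choice of signs $\|\mu * \mu\|_1 \leq q^{3/2} \|\mu * \mu\|_2 \leq \sqrt{3/q}$.
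\end{proof}

\begin{lem}
\label{haagerup}
Let $\Gamma = H * \langle u \rangle$ be the free product of a group $H$ and an infinite cyclic group. If $\gamma$ is a finitely supported function on $H$ with $\|\gamma\|_2 \leq 1$, then for $l \geq 0$
$$ \|(u\gamma)^l\|_{\op} \leq (l+1) \max\{1, \|\gamma\|_{\op}\}. $$
\end{lem}

\begin{proof}
Let $\Gamma_+$ and $\Gamma_-$ be the sets of reduced words beginning with a positive and with a negative power of $u$, respectively. Let $P_+$ and $P_-$ be the corresponding coordinate projections in $\ell_2(\Gamma)$. The sets $x\Gamma_+$ and $x\Gamma_-$, $x \in H$, are all pairwise disjoint. Hence
$$ \|\gamma P_+\| \leq 1, \qquad \|P_- \gamma\| = \|\gamma^* P_-\| \leq 1, \qquad P_- \gamma P_+ = 0. $$
Write $u = u_+ + u_-$ with $u_- = uP_-$ and $u_+ = u(\id - P_-)$. Since $u_+ = P_+ u_+$, we have $\|\gamma u_+\| \leq 1$, $\|u_- \gamma\| \leq 1$ and $u_- \gamma u_+ = 0$. Therefore
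$$ (u\gamma)^l = \sum_{i=0}^{l} (u_+ \gamma)^i (u_- \gamma)^{l-i}. $$
For $i \geq 1$ the operator $(u_+\gamma)^i = u_+ (\gamma u_+)^{i-1} \gamma$ has norm at most $\|\gamma\|_{\op}$, and the lemma follows.
\end{proof}

Let $\Gamma_0$ be the trivial group and for $t \geq 1$ let
$$ H_t = \Gamma_{t-1} \times M^k, \qquad \Gamma_t = H_t * \langle u_t \rangle, $$
where $u_t$ has infinite order. These groups are residually finite, since this property is preserved by direct products and by free products \cite{gruenberg}.

For a function $\varphi : M \to \mathbb{C}$, let $\varphi_{t,j}$ be its copy on the $j$-th factor $M$ of $H_t$. For a fixed $t$, the functions $\varphi_{t,1}, \ldots, \varphi_{t,k}$ commute with each other and with all functions on $\Gamma_{t-1}$. Given $\varphi$ and complex numbers $c = (c_0, \ldots, c_{4m-4})$, let $\sigma_0$ be the unit element and define
\begin{equation}
\label{recursion}
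\tau_t = u_t \, \sigma_{t-1} \, \varphi_{t,1} \cdots \varphi_{t,k}, \qquad \sigma_t = \sum_{l=0}^{4m-4} c_l \tau_t^l.
\end{equation}
We write $\tau_t[\varphi, c]$ and $\sigma_t[\varphi, c]$ to show the dependence on the data.

\begin{lem}
\label{monomial}
Let $h \geq 1$ and $\rho = (8m^{3/2})^h$. There exist a finite set $\Sigma \subset \Gamma_h$ and an integer $L$ independent of $q$ such that the following holds.
\begin{enumerate}
\item[(i)] Every function $\tau_h[\varphi, c]$ vanishes outside $\Sigma$. Its value at $x \in \Sigma$ is a single product
$$ \varphi(b_1) \cdots \varphi(b_p) \, c_{l_1} \cdots c_{l_{p'}}, \qquad p \leq L, $$
in which $b_1, \ldots, b_p$ and $l_1, \ldots, l_{p'}$ depend only on $x$.
\item[(ii)] If $\|\varphi\|_{\op} \leq 1$ and $\sum |c_l|^2 \leq 1$, then $\|\tau_h[\varphi, c]\|_{\op} \leq \rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\tau_t = u_t \gamma$, where $\gamma$ is the tensor product of $\sigma_{t-1}$ and $k$ copies of $\varphi$, regarded as a function on $H_t$. The elements $u_t x_1 u_t x_2 \cdots u_t x_l$ are distinct for distinct finite sequences $(x_1, \ldots, x_l)$ in $H_t$. Hence the value of $\sigma_t$ at such an element is $c_l \gamma(x_1) \cdots \gamma(x_l)$. Part (i) follows by induction, with the bounds $L_1 = k$ and $L_{t+1} = k + 4mL_t$ for the number of factors $\varphi$.

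Under the assumptions of (ii) we have $\|\gamma\|_2 \leq \|\sigma_{t-1}\|_2$ and $\|\gamma\|_{\op} \leq \|\sigma_{t-1}\|_{\op}$. The formula for the values of $\sigma_t$ gives $\|\sigma_t\|_2^2 = \sum |c_l|^2 \|\gamma\|_2^{2l}$, so by induction $\|\sigma_t\|_2 \leq 1$ for all $t$. By Lemma \ref{haagerup} and the Cauchy--Schwarz inequality,
$$ \|\sigma_t\|_{\op} \leq \sum_{l=0}^{4m-4} |c_l| (l+1) \max\{1, \|\sigma_{t-1}\|_{\op}\} \leq (4m)^{3/2} \max\{1, \|\sigma_{t-1}\|_{\op}\}. $$
Thus $\|\tau_h\|_{\op} \leq \|\sigma_{h-1}\|_{\op} \leq \rho$.
\end{proof}

From now on, $\tau_t$ and $\sigma_t$ without brackets denote the real functions $\tau_t[\mu, f]$ and $\sigma_t[\mu, f]$, where $f = (f_l)$. In particular $\sigma_t = F(\tau_t)$ for $t \geq 1$. By \eqref{recursion}, all these functions have $\ell_1$-norm at most $1$. We now come to the estimate announced at the beginning of the section.

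\begin{lem}
\label{overlap}
Let $h \geq 1$ and $\delta > 0$. For every sufficiently large prime $q$ there is a finite quotient $G$ of $\Gamma_h$ such that the image $\tau$ of $\tau_h$ in $\ell_1(G)$ has norm $1$ and
$$ \sum_{x,y \in G} \min \big\{ |\tau(yx^{-1})|, \, g(y) a(x) \big\} \leq 2\rho \sqrt{\|g\|_1 \|a\|_1} + \delta \|a\|_1 $$
for all nonnegative functions $g, a$ on $G$ with $\|g\|_1 \leq 1$.
\end{lem}

\begin{proof}
Let $q \geq 2L/\delta$, and choose an integer $p \geq 1$ with $2^{-p} |\Sigma| \leq \delta/2$. Let $G$ be a finite quotient of $\Gamma_h$ in which distinct elements of $\Sigma \cup (\Sigma\Sigma^{-1})^p$ remain distinct. We identify functions on $\Sigma$ with their images on $G$. By Lemma \ref{monomial}(i), $|\tau| = \tau_h[|\mu|, f]$. This is a probability distribution, so $\|\tau\|_1 = 1$.

For each $x$ there are at most $|\Sigma|$ points $y$ with $\tau(yx^{-1}) \neq 0$. So the points $y$ with $g(y) < 2^{-p}$ contribute at most $\frac{\delta}{2} \|a\|_1$ to the sum. We discard them. It remains to prove the inequality with $\delta/2$ in place of $\delta$ for a function $g$ supported on at most $2^p$ points.

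Let $\mathbf{1}$ be the sequence of ones and put
$$ \omega = \tau_h[q^{-2} 1_M, f], \qquad \chi_0 = \tau_h[1_D, \mathbf{1}], \qquad \chi = \tau_h[1_D - 1/q, \mathbf{1}]. $$
By Lemma \ref{monomial}(i), $\omega$ is positive on $\Sigma$, the function $\chi_0$ takes only the values $0$ and $1$, and $|\tau| = \chi_0 \, \omega$ pointwise. The values of $\chi_0$ and $\chi$ are products of at most $L$ numbers from $[-1,1]$, and corresponding factors differ by $1/q$. Hence $|\chi_0 - \chi| \leq L/q \leq \delta/2$. It follows that our sum is at most $\frac{\delta}{2}\|a\|_1 + \Theta$, where
$$ \Theta = \sum_{x,y \in G} \chi(yx^{-1}) \min \big\{ \omega(yx^{-1}), \, g(y)a(x) \big\}. $$

The Cauchy distribution $d\beta(\xi) = \frac{2 \, d\xi}{\pi(1 + 4\xi^2)}$ has the characteristic function $e^{-|s|/2}$. Therefore, with the convention that powers of $0$ equal $0$,
$$ \min\{s, s'\} = \int_{\mathbb{R}} s^{\frac12 + i\xi} \, (s')^{\frac12 - i\xi} \, d\beta(\xi), \qquad s, s' \geq 0. $$
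Taking powers pointwise, we obtain
\begin{equation}
\label{cauchy}
\Theta = \int_{\mathbb{R}} \big\langle \gamma_\xi * a^{\frac12 - i\xi}, \, g^{\frac12 + i\xi} \big\rangle \, d\beta(\xi),
\end{equation}
where $\gamma_\xi$ is the pointwise product of $\chi$ and $\omega^{\frac12 + i\xi}$. By Lemma \ref{monomial}(i),
$$ \gamma_\xi = \tau_h \big[ q^{-1-2i\xi} (1_D - 1/q), \ (f_l^{\frac12 + i\xi})_l \big]. $$
So Lemmas \ref{paraboloid} and \ref{monomial}(ii) show that $\|\gamma_\xi\|_{\op} \leq \rho$ in the group $\Gamma_h$.

We transfer this bound to $G$ for vectors with small support. Write $\gamma = \gamma_\xi$. The function $(\gamma\gamma^*)^p$ on $\Gamma_h$ is bounded by $\rho^{2p}$ and supported in $(\Sigma\Sigma^{-1})^p$. Hence its image on $G$ is also bounded by $\rho^{2p}$. If $v \in \ell_2(G)$ is a unit vector supported on at most $2^p$ points, then Jensen's inequality for the positive operator $\gamma\gamma^*$ gives
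$$ \|\gamma^* v\|_2^{2p} = \langle \gamma\gamma^* v, v \rangle^p \leq \langle (\gamma\gamma^*)^p v, v \rangle \leq \rho^{2p} \|v\|_1^2 \leq 2^p \rho^{2p}. $$
Thus $\|\gamma^* v\|_2 \leq 2\rho$. Consequently, the integrand in \eqref{cauchy} has modulus at most $2\rho \sqrt{\|g\|_1 \|a\|_1}$, and the lemma is proved.
\end{proof}

\section{Proof of Proposition \ref{finite}}
\label{secfinite}

The space $X$ will be the solution space of a linear recursion on a $k$-ary tree of height $h$. Its projection constant will be controlled by relations between neighbouring nodes only, and so it will not depend on $h$. On the other hand, by Lemma \ref{overlap} each of the $k^h$ leaves will require about $n/\rho^2$ coordinates of $\ell_1^r$.

Apply Lemma \ref{overlap} with $\delta = 2^{-h-3}$ and with $q$ so large that $\sqrt{3/q} \leq 1/(k\theta)$. Put $n = |G|$. Finitely supported real functions on $\Gamma_h$ act on the real space $\ell_1(G)$ by left convolution, with norm at most their $\ell_1$-norm.

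Let $\mathcal{T}$ be the tree of all words of length at most $h$ in the letters $1, \ldots, k$. The parent of a nonempty word $w$ is denoted by $w^-$. For a word $w$ of length $t \geq 1$ with the last letter $j$, define contractions on $\ell_1(G)$ by
$$ R_w = u_t \, \sigma_{t-1} \, \mu_{t,j}, \qquad B_w = \prod_{i \neq j} \mu_{t,i}. $$
They satisfy
\begin{align}
R_w B_w &= \tau_t, \label{rel1} \\
\|R_{w'} B_w\| &\leq \frac{1}{k\theta} && \text{if } w' \neq w \text{ has the same parent as } w, \label{rel2} \\
\|R_{w'} (1 - \tau_t)^4\| &\leq \frac{16}{m^4} = \frac{1}{4k\theta} && \text{if } w' \text{ is a child of } w. \label{rel3}
\end{align}
Indeed, \eqref{rel1} is the definition \eqref{recursion}. If $w'$ in \eqref{rel2} ends with the letter $i$, then $R_{w'} B_w$ contains the factor $\mu_{t,i}^2$, and Lemma \ref{paraboloid} applies. If $w'$ in \eqref{rel3} ends with $i$, then $R_{w'} = u_{t+1} \, \mu_{t+1,i} \, F(\tau_t)$, and \eqref{smooth} applies.

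Let $Z$ be the $\ell_1$-sum of copies of $\ell_1(G)$ indexed by $\mathcal{T}$, so that $Z = \ell_1^N$ with $N = n|\mathcal{T}|$. Let $Z'$ be the same sum over the nonempty words. Define
$$ \Phi : Z \to Z', \qquad (\Phi z)_w = z_w - \theta R_w z_{w^-}, \qquad X = \ker \Phi. $$
An element of $X$ is determined by its component at the root, and this component is arbitrary. So $\dim X = n$. Clearly $\|\Phi\| \leq 1 + k\theta$.

\emph{The projection.} We construct an approximate right inverse $\Psi : Z' \to Z$ of $\Phi$. Let $Q(z) = 4 - 6z + 4z^2 - z^3$, so that $(1-z)^4 + zQ(z) = 1$ and $\|Q(\tau_t)\| \leq 15$. If $y$ belongs to the summand of $Z'$ indexed by a word $w$ of length $t$, let $\Psi y$ have the two components
$$ (\Psi y)_w = (1 - \tau_t)^4 y, \qquad (\Psi y)_{w^-} = -\theta^{-1} B_w Q(\tau_t) y, $$
and no others. Then $\|\Psi\| \leq 17$. By \eqref{rel1}, the component of $\Phi\Psi y$ at $w$ equals $y$. The remaining nonzero components can occur only
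\begin{itemize}
\item at the children of $w$, with total norm at most $\|y\|/4$ by \eqref{rel3};
\item at the other children of $w^-$, with total norm at most $15\|y\|/\theta$ by \eqref{rel2};
\item at $w^-$, if it is not the root, with norm at most $15\|y\|/\theta$.
\end{itemize}
Since $Z'$ is an $\ell_1$-sum, we conclude that $\|\Phi\Psi - \id\| \leq 1/2$. Therefore
$$ P = \id - \Psi (\Phi\Psi)^{-1} \Phi $$
is a projection from $Z$ onto $X$, and
\begin{equation}
\label{near}
\|z - Pz\| \leq 34 \|\Phi z\|, \qquad z \in Z.
\end{equation}
In particular, $\|P\| \leq 1 + 34(1 + 2^{82}) \leq 2^{88}$.

\emph{The lower bound.} Let $w$ be a leaf, that is, a word of length $h$. For $y \in \ell_1(G)$, let $z \in Z$ have the components $z_w = \tau_h y$ and $z_{w^-} = \theta^{-1} B_w y$, and no others. By \eqref{rel1} we have $(\Phi z)_w = 0$, and by \eqref{rel2} we have $\|\Phi z\| \leq 2\|y\|/\theta$. Put $J_w y = Pz$. By \eqref{near}, the operator $J_w : \ell_1(G) \to X$ satisfies
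\begin{equation}
\label{leaf}
\|J_w\| \leq 2, \qquad \|(J_w y)_w - \tau_h y\|_1 \leq \frac14 \|y\|_1.
\end{equation}

Now let $UV = \id_X$ as in the proposition. We can assume that $\|U\| = 1$, and we write $C = \|V\|$. Since $r \geq n$, we can also assume that $C \leq 2^h$. Let $(e_i)$ and $(e_x)$ be the unit vector bases of $\ell_1^r$ and $\ell_1(G)$. For a leaf $w$ and $1 \leq i \leq r$ define functions on $G$ by
$$ g_{i,w} = (Ue_i)_w, \qquad a_{i,w}(x) = (V J_w e_x)_i. $$
Summing over all $i$ and all leaves $w$, we have
\begin{equation}
\label{budget}
\sum_{i,w} \|g_{i,w}\|_1 \leq r, \qquad \sum_{i,w} \|a_{i,w}\|_1 \leq 2C k^h n,
\end{equation}
and each $g_{i,w}$ has norm at most $1$.

The function $(J_w e_x)_w = \sum_i a_{i,w}(x) g_{i,w}$ is, by \eqref{leaf}, within distance $1/4$ of the function $y \mapsto \tau(yx^{-1})$, which has norm $1$. Hence, for every leaf $w$ and every $x \in G$,
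\begin{align*}
\frac34 &\leq \sum_{y \in G} \min \Big\{ |\tau(yx^{-1})|, \, \Big| \sum_{i=1}^r g_{i,w}(y) a_{i,w}(x) \Big| \Big\} \\
&\leq \sum_{i=1}^r \sum_{y \in G} \min \big\{ |\tau(yx^{-1})|, \, |g_{i,w}(y)| \, |a_{i,w}(x)| \big\}.
\end{align*}
We sum this over $x$ and $w$, and then apply Lemma \ref{overlap}, the Cauchy--Schwarz inequality and \eqref{budget}. This gives
$$ \frac34 k^h n \leq 2\rho \sqrt{2Cr k^h n} + 2\delta C k^h n. $$
As $2\delta C \leq 1/4$ and $\rho^2 = (64m^3)^h = (k/2)^h$, we arrive at
$$ Cr \geq \frac{k^h n}{32\rho^2} = 2^{h-5} n. $$
This completes the proof of Proposition \ref{finite}. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{corollary}}
\label{secmain}

The last tool is a theorem of Lindenstrauss and Pe{\l}czy\'nski \cite{lp}. We recall its proof in order to make the constant explicit. Here $K_G$ is the Grothendieck constant.

\begin{lem}
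\label{unconditional}
Let $X$ be an $n$-dimensional subspace of $\ell_1^N$ which is the range of a projection $P$ of norm at most $\lambda$. If $X$ has a $C$-unconditional basis, then $X$ is $\sqrt{3} K_G \lambda C^2$-isomorphic to $\ell_1^n$.
\end{lem}

\begin{proof}
Let $(x_i)$ be such a basis, normalized, and let $x = \sum a_i x_i$. The Khintchine and Minkowski inequalities give
$$ \Big( \sum a_i^2 \Big)^{1/2} \leq \sqrt{3} \, \mathbb{E} \Big\| \sum \pm a_i x_i \Big\|_1 \leq \sqrt{3} C \|x\|. $$
So the coordinate map $T : X \to \ell_2^n$ has norm at most $\sqrt{3}C$. By Grothendieck's theorem (see \cite{lp}), the operator $TP : \ell_1^N \to \ell_2^n$ has $1$-summing norm at most $K_G \|TP\|$. Hence
$$ \|x\| \leq \sum |a_i| = \sum \|TP(a_i x_i)\| \leq \sqrt{3} K_G \lambda C \max_{\pm} \Big\| \sum \pm a_i x_i \Big\| \leq \sqrt{3} K_G \lambda C^2 \|x\|. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
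Put $\lambda = 2^{88}$. Let $X_j \subset \ell_1^{N_j}$ be the space from Proposition \ref{finite} with $h = j$, let $n_j$ be its dimension, and let $P_j : \ell_1^{N_j} \to X_j$ be a projection of norm at most $\lambda$. Put $E_j = X_j^*$ and let $Y$ be the space \eqref{sum}.

The identity of $E_j$ is the composition of $P_j^* : E_j \to \ell_\infty^{N_j}$ with the restriction map $\ell_\infty^{N_j} \to E_j$. Applying these maps pointwise, we obtain operators $A : Y \to Y_0$ and $B : Y_0 \to Y$ with $BA = \id_Y$, $\|A\| \leq \lambda$ and $\|B\| \leq 1$, where
$$ Y_0 = \Big( \bigoplus_{j=1}^{\infty} C(K_j, \ell_\infty^{N_j}) \Big)_{\ell_\infty}. $$
The space $Y_0$ is an $\ell_\infty$-sum of copies of the spaces $C(K_j)$, and each $K_j$ is extremally disconnected. So $A$ extends to any superspace of $Y$ with the same norm. Composing the extension with $B$, we get a projection onto $Y$ of norm at most $\lambda$. Thus $Y$ is $\lambda$-injective.

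Suppose that for some $s \geq 1$ the space $Y^s$, with the maximum norm, is $C$-isomorphic to a Banach lattice. This space is again of the form \eqref{sum}, with $E_j$ replaced by the dual of the $\ell_1$-sum $X_j^s$. By Theorem \ref{transfer} and duality, every $X_j^s$ has a $C$-unconditional basis. It is also the range of a projection of norm at most $\lambda$ in $\ell_1^{sN_j}$. By Lemma \ref{unconditional}, it is $\sqrt{3} K_G \lambda C^2$-isomorphic to $\ell_1^{sn_j}$. Since $X_j$ is the range of a norm-one projection in $X_j^s$, Proposition \ref{finite} with $r = sn_j$ yields
$$ \sqrt{3} K_G \lambda C^2 s \geq 2^{j-5} \qquad \text{for all } j, $$
which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
In the real case the space $Y$ works, because $C(L)$ is a Banach lattice. In the complex case we take the complexification of $Y$. It is isomorphic to a complemented subspace of an $\ell_\infty$-sum of copies of the complex spaces $C(K_j)$, so it is injective by Hasumi's theorem. As a real space it is isomorphic to $Y^2$, while a complex space $C(L)$ is isomorphic, as a real space, to a Banach lattice. So the two cannot be isomorphic. The last assertion follows from the description of $1$-injective spaces recalled in the Introduction.
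\end{proof}

\section{Concluding remarks}

We have shown that a finite projection constant does not force a Banach space to have any lattice structure. Our constant $2^{88}$ is certainly far from optimal. However, the method cannot reach all $\lambda > 1$. By \cite{deregowska}, finite-dimensional spaces with projection constants at most $\lambda < 22/21$ are uniformly isomorphic to the spaces $\ell_\infty^n$.

\begin{problem}
Determine the infimum of the numbers $\lambda$ for which some $\lambda$-injective space is not isomorphic to a $1$-injective space. Is it greater than $1$?
\end{problem}

The space $S$ in Section \ref{secrigid} has weight at most $\mathfrak{c}$, so the space $Y$ has cardinality at most $2^{\mathfrak{c}}$. By \cite{lindenstrauss}, no counterexample embeds into $\ell_\infty$, and by \cite{haydon} no counterexample is a bidual space. This leaves two natural cases that we have not settled.

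\begin{problem}
Is every injective dual Banach space isomorphic to a space $L_\infty(\mu)$? Does ZFC provide an injective space of density $\mathfrak{c}$ which is not isomorphic to a $1$-injective space?
\end{problem}

Finally, our example differs from the $1$-injective spaces because it is not a space of continuous functions at all. The argument therefore says nothing about the following classical special case.

\begin{problem}
Suppose that $C(L)$ is injective. Must it be isomorphic to $C(K)$ for some extremally disconnected compact space $K$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{aviles} A. Avil\'es, F. Cabello S\'anchez, J. M. F. Castillo, M. Gonz\'alez, Y. Moreno, \emph{Separably Injective Banach Spaces}, Lecture Notes in Math. 2132, Springer, 2016.

\bibitem{bonnet} R. Bonnet, S. Shelah, \emph{Narrow Boolean algebras}, Ann. Pure Appl. Logic 28 (1985), 1--12.

\bibitem{deregowska} B. Der\k{e}gowska, B. Lewandowska, \emph{Linear stability in the finite-dimensional $P_\lambda$ problem near $\lambda=1$}, arXiv:2612.13590.

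\bibitem{goodner} D. B. Goodner, \emph{Projections in normed linear spaces}, Trans. Amer. Math. Soc. 69 (1950), 89--108.

\bibitem{gruenberg} K. W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) 7 (1957), 29--62.

\bibitem{haagerup} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{hasumi} M. Hasumi, \emph{The extension property of complex Banach spaces}, T\^ohoku Math. J. 10 (1958), 135--142.

\bibitem{haydon} R. Haydon, \emph{On dual $L^1$-spaces and injective bidual Banach spaces}, Israel J. Math. 31 (1978), 142--152.

\bibitem{hevia} D. de Hevia, G. Mart\'inez-Cervantes, A. Salguero-Alarc\'on, P. Tradacete, \emph{A negative solution to the complemented subspace problem for Banach lattices}, arXiv:2310.02196.

\bibitem{isbell} J. R. Isbell, Z. Semadeni, \emph{Projection constants and spaces of continuous functions}, Trans. Amer. Math. Soc. 107 (1963), 38--48.

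\bibitem{kelley} J. L. Kelley, \emph{Banach spaces with the extension property}, Trans. Amer. Math. Soc. 72 (1952), 323--326.

\bibitem{kobos2015} T. Kobos, \emph{A uniform estimate of the relative projection constant}, arXiv:1508.03518.

\bibitem{koboshyper} T. Kobos, \emph{Finite-dimensional normed spaces without small-norm hyperplane projections}, arXiv:2610.09113.

\bibitem{kobosstab} T. Kobos, \emph{A simple proof of the characterization of $\ell_\infty^n$ by norm-one projections and a stability estimate}, arXiv:2611.19902.

\bibitem{koszmider} P. Koszmider, \emph{Banach spaces of continuous functions with few operators}, Math. Ann. 330 (2004), 151--183.

\bibitem{lassak} M. Lassak, S. J. Szarek, \emph{Banach--Mazur distance and related methods of comparing convex bodies}, arXiv:2611.21947.

\bibitem{lindenstrauss} J. Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. 5 (1967), 153--156.

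\bibitem{lp} J. Lindenstrauss, A. Pe{\l}czy\'nski, \emph{Absolutely summing operators in $\mathcal{L}_p$-spaces and their applications}, Studia Math. 29 (1968), 275--326.

\bibitem{lt1} J. Lindenstrauss, L. Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

\bibitem{lt2} J. Lindenstrauss, L. Tzafriri, \emph{Classical Banach Spaces II}, Springer, 1979.

\bibitem{nachbin} L. Nachbin, \emph{A theorem of the Hahn--Banach type for linear transformations}, Trans. Amer. Math. Soc. 68 (1950), 28--46.

\bibitem{plebanek} G. Plebanek, A. Salguero-Alarc\'on, \emph{The complemented subspace problem for $C(K)$-spaces: a counterexample}, Adv. Math. 426 (2023), 109103.

\bibitem{rosenthal} H. P. Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. 37 (1970), 13--36.

\bibitem{shelah} S. Shelah, J. Stepr\=ans, \emph{A Banach space on which there are few operators}, Proc. Amer. Math. Soc. 104 (1988), 101--105.

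\bibitem{todorcevic} S. Todor\v{c}evi\'c, \emph{Remarks on chain conditions in products}, Compositio Math. 55 (1985), 295--302.

\bibitem{zippin} M. Zippin, \emph{The finite-dimensional $P_\lambda$ spaces with small $\lambda$}, Israel J. Math. 39 (1981), 359--364; correction, ibid. 48 (1984), 255--256.

\bibitem{zippinsurvey} M. Zippin, \emph{Extension of bounded linear operators}, in: Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1703--1741.

\end{thebibliography}

\end{document}
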